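\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{mathptmx}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{{\bf E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\law}{\overset{\rm in\,law}{=}}

\begin{document}
\title{On Barnes Beta Distributions with Complex Parameters and the Law of Multiplicative Chaos with the Morris Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Barnes beta distributions of all types, with complex parameters in the right half-plane, are classified. The Morris integral distribution is extended to complex conjugate parameters and is proved to be the law of the mass of multiplicative chaos on the circle against a weight with a root and a jump singularity. The result holds in the subcritical, critical, and dual supercritical phases, whenever the mass is finite, and the entire weighted measure is expressed through explicit independent variables. As applications, the complex-valued mass with unequal real parameters is described, and the supercritical conjecture of Chhaibi and Najnudel on the circular beta ensemble is proved.
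\end{abstract}

\section{Introduction}
\noindent This paper concerns Barnes beta distributions and their relation to gaussian multiplicative chaos. The distribution $\beta_{M,N}(a,b)$ has as its Mellin transform an alternating product of $2^N$ ratios of multiple gamma functions of order $M$. Ostrovsky constructed it for positive parameters, first when $N\geq M$ \cite{O13} and then when $N=M-1$ \cite{O16}. In \cite{O16} he also used these laws to build, for $\tau>1$ and $\lambda_1,\lambda_2\geq0$, a distribution whose moments of order $n<\tau$ are the Morris integrals with the weight
\begin{equation}\label{weight}
w_{\lambda_1,\lambda_2}(\psi)=e^{i\psi(\lambda_1-\lambda_2)/2}\,|1+e^{i\psi}|^{\lambda_1+\lambda_2},\qquad -\pi<\psi<\pi.
\end{equation}
He conjectured that for $\lambda_1=\lambda_2$ it is the law of the integral of \eqref{weight} against the chaos measure of the circle at inverse temperature $\tau^{-1/2}$, and he left the case $\lambda_1\neq\lambda_2$ as an open problem.

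The case of equal real parameters has since been settled. Remy \cite{Remy} proved the formula of Fyodorov and Bouchaud \cite{FB}, which is the case $\lambda_1=\lambda_2=0$, and Remy and Zhu \cite{RZ} proved Ostrovsky's conjecture. Both proofs use Liouville conformal field theory. For the constant weight and $\tau\geq1$, Chhaibi and Najnudel \cite{CN} found the law of the whole measure: after normalization, it is the spectral measure of the circular beta ensemble of Dyson index $2\tau$. A second proof for $\tau>1$ is in \cite{LN}, and the consequences of this circle of ideas for the maximum of the characteristic polynomial are in \cite{LNPZ}. Chhaibi and Najnudel \cite[Section 2]{CN} conjectured that their identity extends to $\tau<1$ with the atomic dual chaos of \cite{BJRV}. To our knowledge, this conjecture and the problem of unequal parameters have remained open.

Our first contribution is to sharpen the existence theorem of \cite{O16} to a necessary and sufficient condition, valid for all $M,N$ and all complex parameters with positive real parts (Theorem \ref{class}). Conjugate pairs of parameters give new distributions, while $N\leq M-2$ never gives any.

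Our main contribution is Theorem \ref{main}. The weight \eqref{weight} is positive exactly when $\lambda_2=\bar\lambda_1$. For every such weight and every $\tau>0$ we decide whether the mass is finite. When it is, we determine the law of the whole weighted measure and show that the mass has the Morris distribution. This contains the Morris law of \cite{RZ} (real $\lambda_1$, $\tau>1$) and the main theorem of \cite{CN} ($\lambda_1=0$, $\tau\geq1$), and the proof uses neither. The case $\lambda_1=0$, $\tau<1$ is the conjecture of \cite{CN}. For unequal real parameters we prove the Morris formula for fractional moments when $|\lambda_1-\lambda_2|\leq1$. We also represent the mass by a series in independent variables, which terminates when $\lambda_1-\lambda_2$ is an integer.

The proof rests on a loop equation for the chaos measure, which closes on finitely many Fourier coefficients and can be solved there. Several ingredients come from earlier work. Gaussian integration by parts underlies the Ward identities of \cite{KRV}, and loop equations are used in \cite{BH} to characterize the $\mathrm{Sine}_\beta$ process. Our bilinear form $\Pi$ is a relative of the Poisson bracket of orthogonal polynomials studied in \cite{CS}. The deformed Verblunsky coefficients and their densities are due to Bourgade, Nikeghbali, and Rouault \cite{BNR}, who found them for circular Jacobi ensembles, and tilted coefficients describe rooted measures in \cite{AN}, \cite{CMNN}. The idea of reading the mass off the coefficients is from \cite{CN}.

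Section 2 collects the background. Section 3 classifies Barnes beta distributions. Section 4 states the results on the Morris weight, and Section 5 specializes them to $\tau\leq1$. The proofs are in Section 6 and open questions in Section 7.

\section{A Review of Multiple Gamma Functions, Chaos Measures, and Orthogonal Polynomials}
\noindent Let $w,a_1,\dots,a_M$ have positive real parts, and let $\sum_j r_j(w)t^j$ be the Laurent series of $e^{-wt}/\prod_i(1-e^{-a_it})$ at $t=0$. We define the multiple gamma function by the formula of Ruijsenaars \cite{Ruij},
\begin{equation}\label{ruij}
\log\Gamma_M(w\,|\,a)=\int_0^\infty\Bigl(\frac{e^{-wt}}{\prod_i(1-e^{-a_it})}-\sum_{j<0}r_j(w)t^j-r_0(w)e^{-t}\Bigr)\frac{dt}{t}.
\end{equation}
For $\tau>0$ one has $\Gamma_1(w\,|\,\tau)=\tau^{w/\tau-1/2}\Gamma(w/\tau)/\sqrt{2\pi}$. The function $\Gamma_2(w)=\Gamma_2(w\,|\,1,\tau)$ satisfies $\Gamma_2(w)=\Gamma_1(w\,|\,\tau)\Gamma_2(w+1)$, and $1/\Gamma_2$ is entire and vanishes at $0$.

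Given $b=(b_0,\dots,b_N)$ and $S\subset\{1,\dots,N\}$, put $b_S=b_0+\sum_{j\in S}b_j$. Following \cite{O13}, let
\begin{gather*}
\eta_{M,N}(q\,|\,a,b)=\prod_S\Bigl(\frac{\Gamma_M(q+b_S\,|\,a)}{\Gamma_M(b_S\,|\,a)}\Bigr)^{(-1)^{|S|}},\\
k(t)=e^{-b_0t}\,\frac{\prod_{j=1}^N(1-e^{-b_jt})}{\prod_{i=1}^M(1-e^{-a_it})},\qquad d=M-N,\qquad \kappa=\frac{b_1\cdots b_N}{a_1\cdots a_M}.
\end{gather*}
Near $t=0$ we have $k(t)=t^{-d}(\kappa+O(t))$. Hence $(e^{-qt}-1)k(t)=\sum_{j>-d}p_j(q)t^j$, where $p_j$ is a polynomial of degree at most $j+d$. If all $b_S$ and $q+b_S$ have positive real parts, then \eqref{ruij} gives
\begin{equation}\label{LK}
\log\eta_{M,N}(q\,|\,a,b)=\int_0^\infty\Bigl((e^{-qt}-1)k(t)-\sum_{j<0}p_j(q)t^j-p_0(q)e^{-t}\Bigr)\frac{dt}{t}.
\end{equation}
The terms with $p_j$ are absent if $d\leq0$, and they reduce to $+\kappa qe^{-t}$ if $d=1$.

We next recall chaos measures on $\mathbb T=\mathbb R/2\pi\mathbb Z$. We write $\mu(f)=\int f\,d\mu$. Let $A_j,\tilde A_j$ be independent standard gaussians and, for $0<r<1$,
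\[
V_r(\psi)=\sum_{j\geq1}\sqrt{2r^j/j}\,(A_j\cos j\psi+\tilde A_j\sin j\psi).
\]
This is a smooth field with covariance $K_r(x-y)=-2\log|1-re^{i(x-y)}|$.

\begin{definition}[Chaos measures]
For $\tau>1$ let
\begin{equation}\label{chaos}
\M_\tau(d\psi)=\Gamma(1-1/\tau)\,\lim_{r\uparrow1}\,(1-r)^{1/\tau}e^{V_r(\psi)/\sqrt\tau}\,\frac{d\psi}{2\pi},
\end{equation}
and let $\M_1=\lim_{\tau\downarrow1}\M_\tau$. For $\tau<1$ let $\M_\tau=\sum_is_i\delta_{x_i}$, where, given $\M_{1/\tau}$, the points $(x_i,s_i)$ form a Poisson process of intensity $\M_{1/\tau}(dx)\,\tau s^{-1-\tau}ds/\Gamma(1-\tau)$ on $\mathbb T\times(0,\infty)$.
\end{definition}

We use the following known facts. Both limits exist weakly in probability and are a.s.\ non-zero and non-atomic, and $\E[\M_\tau(1)]=\Gamma(1-1/\tau)$ for $\tau>1$. See \cite{Ber}, \cite{Kah} for $\tau>1$, and \cite{APS}, \cite{DRSV}, \cite[Section 1.3]{CN} for $\tau=1$. For $\tau<1$, $\M_\tau$ is the dual chaos of \cite{BJRV}, and for continuous $\phi$ with $\Re\phi>0$,
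\begin{equation}\label{dual}
\E\bigl[e^{-\M_\tau(\phi)}\,\big|\,\M_{1/\tau}\bigr]=e^{-\M_{1/\tau}(\phi^\tau)}.
\end{equation}
In particular, for measurable $w\geq0$,
\begin{equation}\label{stable}
\M_\tau(w)\law\M_{1/\tau}(w^\tau)^{1/\tau}S_\tau,\qquad \E[S_\tau^q]=\frac{\Gamma(1-q/\tau)}{\Gamma(1-q)},\quad\Re q<\tau,
\end{equation}
where $S_\tau$ is an independent positive stable variable. For every $\tau>0$ the law of $\M_\tau$ is rotation invariant, and a.s.\ $\M_\tau$ is finite, has infinite support, and does not charge a given point.

Finally, we need some facts on orthogonal polynomials, see \cite[Sections 1.5, 1.7]{Simon}. Throughout, $z=-e^{i\psi}$, so that $w_{\lambda_1,\lambda_2}=(1-z)^{\lambda_1}(1-\bar z)^{\lambda_2}$ with principal branches. A prime on a function on $\mathbb T$ means $d/d\psi$, and $\langle f\rangle=\int f\,d\psi/2\pi$. Let $\mu$ be a finite measure with infinite support and let $\Phi_n(z)$ be its monic orthogonal polynomials. Put $\Phi_n^*(z)=z^n\overline{\Phi_n(1/\bar z)}$, $u_n=\Phi_n(0)$, and $\rho_n=\mu(|\Phi_n|^2)$. For $n\geq1$, $u_n$ lies in the open unit disk $\mathbb D$ and
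\begin{equation}\label{szego}
\Phi_n=z\Phi_{n-1}+u_n\Phi_{n-1}^*,\quad \Phi_n^*=\Phi_{n-1}^*+\bar u_nz\Phi_{n-1},\quad \rho_n=(1-|u_n|^2)\rho_{n-1}.
\end{equation}
The numbers $-\bar u_n$ are the Verblunsky coefficients, and they determine $\mu/\mu(1)$. The polynomial $\Phi_n^*$ has no zeros in $\overline{\mathbb D}$, and
\begin{equation}\label{min}
\mu(P\overline{\Phi_n^*})=\rho_nP(0)\ \text{ if }\deg P\leq n,\qquad \rho_n=\min_{\deg P\leq n,\ P(0)=1}\mu(|P|^2).
\end{equation}
Let $\mathcal T_n$ be the complex span of $z^j$, $|j|\leq n$. The Bernstein--Szeg\H o formula states that
\begin{equation}\label{BS}
\mu(f)=\rho_n\langle f/|\Phi_n|^2\rangle,\qquad f\in\mathcal T_n.
\end{equation}
The restrictions $c=\mu|_{\mathcal T_n}$ form an open cone $\mathcal C_n$ in a real vector space of dimension $2n+1$. The map $c\mapsto(u_1,\dots,u_n,\rho_n)$ is a diffeomorphism of $\mathcal C_n$ onto $\mathbb D^n\times(0,\infty)$. The deformed coefficients of \cite{BNR} are
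\begin{equation}\label{gamma}
\gamma_n=1-\frac{\Phi_n(1)}{\Phi_{n-1}(1)}=-u_n\bar\omega_{n-1},\qquad \omega_n=\frac{\Phi_n(1)}{\Phi_n^*(1)}=\prod_{j=1}^n\frac{1-\gamma_j}{1-\bar\gamma_j}.
\end{equation}
Thus $|\gamma_n|=|u_n|$, and $(\gamma_1,\dots,\gamma_n)$ and $(u_1,\dots,u_n)$ determine each other.

\section{Classification of Barnes Beta Distributions}
\begin{theorem}[Classification]\label{class}
Let $M,N\geq0$ and let $a_1,\dots,a_M,b_0,\dots,b_N$ be complex numbers with positive real parts. Put $m(x)=\#\{j\geq1:b_j=x\}-\#\{i:a_i=x\}$. The following are equivalent.
\begin{enumerate}
\item[(i)] There is a positive random variable $X$ with $\E[X^q]=\eta_{M,N}(q\,|\,a,b)$ for $q\in i\mathbb R$.
\item[(ii)] $N\geq M-1$, $b_0$ is real, and $m(\bar x)=m(x)$ for all $x\in\mathbb C$.
\end{enumerate}
In this case the identity in (i) holds for $\Re q>-b_0$, and $-\log X$ is infinitely divisible with L\'evy measure $k(t)\,dt/t$ on $(0,\infty)$.
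\end{theorem}
\begin{remark}
For positive parameters, the implication (ii)$\Rightarrow$(i) is due to Ostrovsky \cite{O13}, \cite{O16}, and our proof of it follows his. We write $X=\beta_{M,N}(a,b)$. By \eqref{LK}, $X$ also exists whenever $d\leq0$, $k\geq0$, and all $\Re b_S>0$, and we use the same notation then.
\end{remark}

\section{The Morris Integral Distribution and the Law of the Chaos Measure}
\noindent For $\tau>0$ put $\sigma=1+\tau+\tau(\lambda_1+\lambda_2)$ and
\begin{equation}\label{mdef}
\m(q\,|\,\tau,\lambda_1,\lambda_2)=\tau^{q/\tau}\,\frac{\Gamma_2(\tau-q)}{\Gamma_2(\tau)}\,\frac{\Gamma_2(\sigma-q)}{\Gamma_2(\sigma)}\prod_{j=1}^2\frac{\Gamma_2(1+\tau+\tau\lambda_j)}{\Gamma_2(1+\tau+\tau\lambda_j-q)}.
\end{equation}
This is the Mellin transform of \cite[Theorem 4.1]{O16} without the factor $(2\pi/\Gamma(1-1/\tau))^q$, which we have absorbed in \eqref{chaos}. For real $\sigma$ let $q_*=\min(\tau,\sigma)$.

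\begin{theorem}[Existence]\label{exist}
Let $\tau>0$ and $\sigma>0$. Assume that $\lambda_2=\bar\lambda_1$, or that $\lambda_1,\lambda_2$ are real with $\lambda_1\lambda_2\geq0$. Then $\m(q\,|\,\tau,\lambda_1,\lambda_2)$, $\Re q<q_*$, is the Mellin transform of
\begin{equation}\label{decomp}
\mathcal E^{-1/\tau}\,\beta_{2,2}^{-1}\bigl((1,\tau),(1+\tau,\tau\lambda_1,\tau\lambda_2)\bigr),
\end{equation}
where $\mathcal E$ is an independent standard exponential. The logarithm of \eqref{decomp} is infinitely divisible. The Stieltjes moment problem for its reciprocal is determinate iff $\tau\geq1/2$.
\end{theorem}

We now come to the main result. Write $w_\lambda=w_{\lambda,\bar\lambda}=e^{-\psi\Im\lambda}|1+e^{i\psi}|^{2\Re\lambda}$.

\begin{theorem}[Law of the Weighted Chaos]\label{main}
Let $\tau>0$, $\lambda\in\mathbb C$, $\sigma=1+\tau+2\tau\Re\lambda$, and $Z_\lambda=\M_\tau(w_\lambda)$. Then $Z_\lambda=\infty$ a.s.\ if $\sigma\leq0$. If $\sigma>0$, then $Z_\lambda<\infty$ a.s.\ and the following hold.
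\begin{enumerate}
\item[(i)] The deformed coefficients $\gamma_1,\gamma_2,\dots$ of $w_\lambda\M_\tau$ are independent, and $\gamma_n$ has density on $\mathbb D$ proportional to
\begin{equation}\label{density}
(1-|\gamma|^2)^{\tau n-1}(1-\gamma)^{\tau\lambda}(1-\bar\gamma)^{\tau\bar\lambda}.
\end{equation}
\item[(ii)] They determine the mass, and hence the measure: almost surely,
\[
Z_\lambda=\lim_{n\to\infty}n^{-1/\tau}\prod_{j=1}^n(1-|\gamma_j|^2)^{-1}.
\]
\item[(iii)] $\E[Z_\lambda^q]=\m(q\,|\,\tau,\lambda,\bar\lambda)$ for $\Re q<q_*$, so that $Z_\lambda$ has the law \eqref{decomp}.
\end{enumerate}
\end{theorem}

For other parameters the mass $Z=\M_\tau(w_{\lambda_1,\lambda_2})$ is complex. To describe it, note that $Q_n=\mu(z^n)/\mu(1)$ is a universal function of $\gamma_1,\dots,\gamma_n$, computed recursively from $\mu(\Phi_n)=0$, \eqref{szego}, and \eqref{gamma}. For example, $Q_0=1$, $Q_1=\gamma_1$, and $Q_2=\gamma_1^2+\gamma_2\omega_1(1-|\gamma_1|^2)$.

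\begin{theorem}[Unequal Parameters]\label{unequal}
Let $\tau>0$.
\begin{enumerate}
\item[(i)] If $\lambda_1+\lambda_2$ is real, $\sigma>0$, and $|\Re(\lambda_1-\lambda_2)|\leq1$, then $\Re Z>0$ a.s.\ and
\[
\E[Z^q]=\m(q\,|\,\tau,\lambda_1,\lambda_2),\qquad\Re q<q_*.
\]
\item[(ii)] Let $(\lambda_1,\lambda_2)=(\lambda+\nu,\bar\lambda)$ with $\Re\nu>0$, where $\lambda$, $\sigma>0$, and $\gamma_n$ are as in Theorem \ref{main}. Then
\begin{equation}\label{series}
Z=Z_\lambda\sum_{n\geq0}(-1)^n\binom\nu nQ_n(\gamma_1,\dots,\gamma_n),
\end{equation}
and the series converges absolutely. If $\nu=1$, $x=1+\tau+\tau\lambda$, and $q=p_1+p_2$ satisfies $\Re q<\min(\tau,\sigma)$, then
\begin{equation}\label{joint}
\E[Z^{p_1}\bar Z^{p_2}]=\m(q\,|\,\tau,\lambda,\bar\lambda)\,\frac{\Gamma(\sigma)}{\Gamma(\sigma-q)}\,\frac{\Gamma(x-q)\,\Gamma(\bar x-q)}{\Gamma(x-p_2)\,\Gamma(\bar x-p_1)}.
\end{equation}
\end{enumerate}
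\end{theorem}
\begin{remark}
Exchanging real $\lambda_1$ and $\lambda_2$ conjugates $Z$, so \eqref{series} covers all the unequal $\lambda_1,\lambda_2\geq0$ of \cite{O16}. The restriction on $\lambda_1-\lambda_2$ in (i) cannot be dropped. For $(\lambda_1,\lambda_2)=(1,-1)$ the variable $Z=-Z_0\gamma_1$ is rotation invariant, so $\E[Z^{-1}]=0$, while $\m(-1\,|\,\tau,1,-1)>0$.
\end{remark}

\section{Application to the Supercritical and Critical Phases}
\noindent Let $\Sigma_\tau$ be the random probability measure whose Verblunsky coefficients $\alpha_0,\alpha_1,\dots$ are independent and rotation invariant, with $|\alpha_{n-1}|^2$ of law $\mathrm{Beta}(1,\tau n)$. This is the spectral measure of the circular beta ensemble of Dyson index $2\tau$, see \cite{CN}, \cite{KN}.

\begin{corollary}[Supercritical Spectral Measure]\label{super}
For every $\tau>0$, $\Sigma_\tau$ has the law of $\M_\tau/\M_\tau(1)$. In particular, for $\tau<1$,
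\[
\Sigma_\tau\law\sum_{i\geq1}P_i\,\delta_{x_i},
\]
where the $x_i$ are conditionally i.i.d.\ samples from $\Sigma_{1/\tau}$, and $(P_i)$ is an independent Poisson--Dirichlet $\mathrm{PD}(\tau,0)$ sequence.
\end{corollary}
\begin{remark}
The case $\tau\geq1$ is due to \cite{CN}, and the case $\tau<1$ proves their conjecture. The dual phase also explains the involution invariance of \cite{O16}. Since $w_\lambda^\tau=w_{\tau\lambda}$, the Mellin transform of \eqref{stable} reads
\[
\m(q\,|\,\tau,\lambda,\bar\lambda)\,\Gamma(1-q)=\m(q/\tau\,|\,1/\tau,\tau\lambda,\tau\bar\lambda)\,\Gamma(1-q/\tau).
\]
\end{remark}

\begin{corollary}[Critical Mass]\label{crit}
$\M_1(w_\lambda)$ is a.s.\ finite iff $\Re\lambda>-1$. In that case $y\mapsto\E[\exp(-e^{-y}\M_1(w_\lambda))]$ is the distribution function of
\begin{equation}\label{gumbel}
G_1+G_2-\log\beta_{2,2}\bigl((1,1),(2,\lambda,\bar\lambda)\bigr),
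\end{equation}
where $G_1,G_2$ are standard Gumbel variables and the three terms are independent.
\end{corollary}
\begin{remark}
For real $\lambda\geq0$, \eqref{gumbel} is the law conjectured in \cite{O16} for the centered maximum of the discrete field with potential $\log w_\lambda$. We do not prove convergence of that maximum.
\end{remark}

\section{Proofs}
\noindent For smooth complex functions $g,\phi$ on $\mathbb T$ and a finite measure $\mu$, define
\[
J_{g,\phi}(x,y)=\tfrac12\bigl(g(x)\phi(y)-g(y)\phi(x)\bigr)\cot\tfrac{x-y}2,\qquad \Pi_\mu(g,\phi)=\iint J_{g,\phi}\,d\mu\,d\mu.
\]
The kernel is continuous, with $J_{g,\phi}=g'\phi-g\phi'$ on the diagonal. The form $\Pi_\mu$ is bilinear and antisymmetric, and for smooth $w$,
\begin{equation}\label{cov}
J_{gw,\phi w}(x,y)=w(x)w(y)J_{g,\phi}(x,y).
\end{equation}

\begin{lemma}[Loop equation]\label{loop}
For all $\tau>0$ and all smooth $g,\phi$ with $\Re\phi>0$, the measure $\mu=\M_\tau$ satisfies
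\begin{equation}\label{LE}
\E\Bigl[e^{-\mu(\phi)}\bigl(\Pi_\mu(g,\phi)+\tau\mu(g')\bigr)\Bigr]=0.
\end{equation}
\end{lemma}
\begin{proof}
The integrand is a weakly continuous function of $\mu$. It is bounded, since its modulus is at most $Ce^{-\epsilon\mu(1)}(\mu(1)+\mu(1)^2)$ with $\epsilon=\min\Re\phi$.

Let $\tau>1$, and let $\mu_r=C_re^{V_r/\sqrt\tau}d\psi$ be the approximating measures in \eqref{chaos}. Integration by parts on the circle gives $\tau\mu_r(g')=-\sqrt\tau\,\mu_r(gV_r')$. We have ${\bf Cov}[V_r'(x),V_r(y)]=K_r'(x-y)$ and $K_r'(0)=0$. Gaussian integration by parts therefore gives
\[
\sqrt\tau\,\E\bigl[e^{-\mu_r(\phi)}\mu_r(gV_r')\bigr]=-\E\Bigl[e^{-\mu_r(\phi)}\iint g(x)\phi(y)K_r'(x-y)\,\mu_r(dx)\mu_r(dy)\Bigr].
\]
Now
\begin{equation}\label{Kprime}
-K_r'(t)=-i\sum_{j\in\mathbb Z}\operatorname{sgn}(j)r^{|j|}e^{ijt}=\chi_r(t)\cot\frac t2,\qquad\chi_r(t)=\frac{4r\sin^2(t/2)}{(1-r)^2+4r\sin^2(t/2)}.
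\end{equation}
Symmetrizing in $x,y$, we obtain \eqref{LE} for $\mu_r$, with $J_{g,\phi}(x,y)$ replaced by $J_{g,\phi}(x,y)\chi_r(x-y)$. Here $0\leq\chi_r\leq1$, and $\chi_r\to1$ locally uniformly off the diagonal. The diagonal is null for $\M_\tau\otimes\M_\tau$, so the integrand converges in probability to that of \eqref{LE}. Bounded convergence proves \eqref{LE} for $\tau>1$, and then for $\tau=1$.

Let $\tau<1$, and put $\tilde\mu=\M_{1/\tau}$, $G=g\phi^{\tau-1}$, $H=\phi^\tau$. The integrals of $se^{-s\phi}$ and $s^2e^{-s\phi}$ against $\tau s^{-1-\tau}ds/\Gamma(1-\tau)$ are $\tau\phi^{\tau-1}$ and $\tau(1-\tau)\phi^{\tau-2}$. Split $\Pi_\mu$ into the sum over pairs of distinct atoms and the diagonal sum. The Mecke formula for Poisson processes, \eqref{dual}, and \eqref{cov} give
\begin{align*}
\E\bigl[e^{-\mu(\phi)}\Pi_\mu(g,\phi)\,|\,\tilde\mu\bigr]&=e^{-\tilde\mu(H)}\Bigl(\tau^2\Pi_{\tilde\mu}(G,H)+\tau(1-\tau)\,\tilde\mu\bigl((g'\phi-g\phi')\phi^{\tau-2}\bigr)\Bigr),\\
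\E\bigl[e^{-\mu(\phi)}\tau\mu(g')\,|\,\tilde\mu\bigr]&=e^{-\tilde\mu(H)}\,\tau^2\tilde\mu(g'\phi^{\tau-1}).
\end{align*}
Since $G'=g'\phi^{\tau-1}-(1-\tau)g\phi'\phi^{\tau-2}$, the sum of the right-hand sides is
\[
\tau^2e^{-\tilde\mu(H)}\bigl(\Pi_{\tilde\mu}(G,H)+\tau^{-1}\tilde\mu(G')\bigr).
\]
As $\Re H>0$, this has mean zero by the case $1/\tau>1$.
\end{proof}

Fix $\tau$. Call $\lambda$ \emph{admissible} if $\sigma>0$ and $Z_\lambda<\infty$ a.s. The value $0$ is admissible. If $\lambda$ is admissible and $\Re\nu\geq0$, then so is $\lambda+\nu$, because $w_\nu$ is bounded. In the next two lemmas $\lambda$ is admissible, $\mu=w_\lambda\M_\tau$, $n\geq1$, $c=\mu|_{\mathcal T_n}\in\mathcal C_n$, and
\[
v=w_\lambda'/w_\lambda=i(\lambda z+\bar\lambda)/(z-1).
\]
If $z,\zeta$ correspond to $x,y$, then $\cot\frac{x-y}2=i\frac{z+\zeta}{z-\zeta}$. It follows that $J_{g,\phi}\in\mathcal T_n\otimes\mathcal T_n$ for $g,\phi\in\mathcal T_n$. So $\Pi_\mu(g,\phi)$ depends only on $c$, and we denote it by $\Pi(g,\phi)$. If in addition $g$ vanishes at $z=1$, then $g'+gv\in\mathcal T_n$. We regard the differential of a smooth function $F:\mathcal C_n\to\mathbb C$ as the element $dF\in\mathcal T_n$ for which $\delta F=\delta c(dF)$.

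\begin{lemma}[Closed equation]\label{closed}
If $g\in\mathcal T_n$ vanishes at $z=1$ and $F\in C_c^\infty(\mathcal C_n)$, then
\begin{equation}\label{FE}
\E[\Pi(g,dF)]=\tau\,\E[F\,c(g'+gv)].
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi\in\mathcal T_n$ with $\Re\phi>0$, and apply \eqref{LE} to the pair $(gh_r,\phi h_r)$, where $h_r=|(1-rz)^\lambda|^2$. Since $|1-z|\leq2|1-rz|$, we have $h_r\leq C(1+w_\lambda)$ and $|gh_r'/h_r|\leq C$ uniformly in $r<1$. As $r\uparrow1$, $h_r\to w_\lambda$ and $h_r'/h_r\to v$ off the point $z=1$. In particular $h_r\M_\tau\to\mu$ in total variation a.s. By \eqref{cov} and bounded convergence,
\[
\E\bigl[e^{-c(\phi)}\bigl(\Pi(g,\phi)+\tau c(g'+gv)\bigr)\bigr]=0.
\]
This is \eqref{FE} for $F=e^{-c(\phi)}$. For $F\in C_c^\infty(\mathcal C_n)$, Fourier inversion of $e^{c(1)}F$ gives $F(c)=\int e^{-c(1+if)}h(f)\,df$, where $f$ runs over the real elements of $\mathcal T_n$ and $h$ is a Schwartz function. For $\phi=1+if$ the integrand in the last display is at most $C(1+\|f\|)$ in modulus, so Fubini's theorem applies.
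\end{proof}

\begin{lemma}[Main lemma]\label{key}
The coefficient $\gamma_n$ is independent of $(\gamma_1,\dots,\gamma_{n-1},\rho_n)$ and has the law \eqref{density}.
\end{lemma}
\begin{proof}
We choose $g$, depending on $c$, so that $F\mapsto\Pi(g,dF)$ differentiates only in $\bar u_n$.

\emph{The choice of $g$.} Put $R=|\Phi_n|^2/\rho_n$ and $B=\Phi_n/\Phi_n^*$. Then $B$ is holomorphic near $\overline{\mathbb D}$, $B(0)=u_n$, $B(1)=\omega_n$, and on the circle
\begin{equation}\label{BR}
B/R=\rho_nz^n/(\Phi_n^*)^2.
\end{equation}
The variation $\delta\Phi_n$ has degree less than $n$ and so is orthogonal to $\Phi_n$. Hence $d\log\rho_n=R$. Next, vary the identity $c(\Phi_n\bar P)=0$ for a fixed $P$ of degree less than $n$, and then take $P=\Phi_{n-1}^*$. By \eqref{min},
\begin{equation}\label{du}
du_n=-\Phi_n\overline{\Phi_{n-1}^*}/\rho_{n-1}=-(B-u_n)R,
\end{equation}
where the second equality uses $(1-|u_n|^2)\Phi_{n-1}^*=\Phi_n^*-\bar u_n\Phi_n$. Let
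\begin{equation}\label{g}
g=(B-\omega_n)R=-du_n+(u_n-\omega_n)\,d\log\rho_n.
\end{equation}
It belongs to $\mathcal T_n$ and vanishes at $z=1$.

\emph{The left-hand side of \eqref{FE}.} Let $G$ be holomorphic near $\overline{\mathbb D}$ and let $H$ be smooth. Letting $r\uparrow1$ in \eqref{Kprime}, we find that the mean of $J_{G,H}$ over $\mathbb T^2$ is
\[
-i\sum_j\operatorname{sgn}(j)\langle Gz^j\rangle\langle Hz^{-j}\rangle=i\langle(G-G(0))H\rangle.
\]
By \eqref{BS} and \eqref{cov}, $\Pi(f,\phi)$ is the mean of $J_{f/R,\phi/R}$ for $f,\phi\in\mathcal T_n$. Therefore
\begin{equation}\label{Pi}
\Pi(R,\phi)=0,\qquad\Pi(g,\phi)=i\langle(B-u_n)\phi/R\rangle=i\bigl(\rho_n\langle z^n\phi\rangle-u_nc(\phi)\bigr).
\end{equation}
The last step uses \eqref{BR}, $\Phi_n^*(0)=1$, and the fact that $z^n\phi$ is a polynomial.

We apply \eqref{Pi} to the coordinate functions. By antisymmetry, $\Pi(g,d\rho_n)=0$. Each $u_j$ is invariant under scaling of $c$, so $c(du_j)=c(d\bar u_j)=0$. For $j<n$ these differentials lie in $\mathcal T_{n-1}$, so $\Pi(g,du_j)=\Pi(g,d\bar u_j)=0$. By \eqref{du}, $\langle z^ndu_n\rangle=0$ and $\langle z^nd\bar u_n\rangle=-1/\rho_{n-1}$. Thus, in the coordinates $(u_1,\dots,u_n,\rho_n)$,
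\begin{equation}\label{lhs}
\Pi(g,dF)=-i(1-|u_n|^2)\,\partial F/\partial\bar u_n.
\end{equation}

\emph{The right-hand side of \eqref{FE}.} We have $\langle B'\rangle=\langle R'/R\rangle=0$, so \eqref{BS} gives $c(g')=\langle BR'/R\rangle$. By \eqref{BR}, $R'/R=B'/B+2(\Phi_n^*)'/\Phi_n^*-in$. The middle term is holomorphic near $\overline{\mathbb D}$ and vanishes at $z=0$, because $d/d\psi=iz\,d/dz$. The mean value property now gives
\begin{equation}\label{rhs}
c(g')=-inu_n,\qquad c(gv)=\Bigl\langle i(\lambda z+\bar\lambda)\frac{B-\omega_n}{z-1}\Bigr\rangle=i\bar\lambda(\omega_n-u_n).
\end{equation}

\emph{The dependence of $g$ on $c$.} Let $e_0=1$, and let $e_1,\dots,e_{2n}$ be a basis of the elements of $\mathcal T_n$ that vanish at $z=1$. For a smooth map $f=\sum_jf_j(c)e_j$ define $\Delta f=\sum_j\Pi(e_j,df_j)$. Our $g$ has $g_0=0$. Applying Lemma \ref{closed} to the pairs $(e_j,Fg_j)$, $j\geq1$, and summing, we get
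\[
\E[\Pi(g,dF)+F\Delta g]=\tau\,\E[F\,c(g'+gv)].
\]
For scalar functions $H_1,H_2$ we have $\Delta(dH_1)=0$, since the Hessian is symmetric and $\Pi$ is antisymmetric. Consequently $\Delta(H_2\,dH_1)=\Pi(dH_1,dH_2)$. By \eqref{g} and \eqref{Pi}, $\Delta g=\Pi(R,d(u_n-\omega_n))=0$. So \eqref{FE} holds for our $g$.

\emph{Solution.} Write $u=u_n$ and $\omega=\omega_{n-1}$, the latter being a function of $u_1,\dots,u_{n-1}$. By \eqref{szego}, $\omega_n-u=\omega(1-|u|^2)/(1+\bar u\omega)$. The smooth positive function
\[
h=(1-|u|^2)^{\tau n}(1+u\bar\omega)^{\tau\lambda}(1+\bar u\omega)^{\tau\bar\lambda}
\]
therefore satisfies $(1-|u|^2)\partial_{\bar u}\log h=-\tau nu+\tau\bar\lambda(\omega_n-u)$. By \eqref{lhs} and \eqref{rhs}, equation \eqref{FE} becomes
\[
\E\Bigl[\frac{1-|u|^2}h\,\partial_{\bar u}(hF)\Bigr]=0,\qquad F\in C_c^\infty(\mathcal C_n).
\]
Thus the law of $(u_1,\dots,u_n,\rho_n)$, multiplied by $(1-|u|^2)/h$, is a Radon measure annihilated by $\partial_{\bar u}$. Being real, it is also annihilated by $\partial_u$. It is therefore the product of Lebesgue measure in $u\in\mathbb D$ and a measure in the other variables. Given those variables, $u$ has density proportional to $h/(1-|u|^2)$. Its rotation $\gamma_n=-u\bar\omega$ then has the law \eqref{density}, which does not depend on them.
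\end{proof}

To fix the scale of the measure we use $L(\mu)=\lim_nn^{1/\tau}\rho_n(\mu)$. The next lemma is an elementary instance of the comparison theory of M\'at\'e, Nevai, and Totik \cite{MNT}.

\begin{lemma}[Comparison]\label{comp}
Let $\mu$ be a finite measure with infinite support, no atom at $z=1$, and $\gamma_n\to0$. Let $w=w_\nu$ with $\Re\nu\geq0$, or let $w=e^f$ with $f$ a real trigonometric polynomial of mean zero. If $L(\mu)$ and $L(w\mu)$ exist and are finite, then $L(w\mu)\leq L(\mu)$. Equality holds for $w=w_1$.
\end{lemma}
\begin{proof}
Let $\varphi_n=\Phi_n/\sqrt{\rho_n}$. The inner product of $\varphi_{n+1}$ and $z\varphi_n$ in $L^2(\mu)$ is $\sqrt{\rho_{n+1}/\rho_n}\to1$. Hence $\|\varphi_{n+j}-z^j\varphi_n\|\to0$, and so $\mu(z^j|\varphi_n|^2)\to0$, for each $j\geq1$. This means that $|\varphi_n|^2\mu\to d\psi/2\pi$ weakly.

Let $P$ be a polynomial of degree $l$ with $P(0)=1$. Testing \eqref{min} with $P\Phi_n^*$ gives $\rho_{n+l}(w\mu)\leq\rho_n(\mu)\,\mu(w|P|^2|\varphi_n|^2)$. Since $w$ is bounded and has at most one discontinuity,
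\[
L(w\mu)\leq L(\mu)\,\langle w|P|^2\rangle.
\]
The last factor can be made arbitrarily close to $1$. If $w=e^f$, write $f=2\Re h$ with $h$ a polynomial and $h(0)=0$, and take Taylor polynomials of $e^{-h}$. If $w=w_\nu$, take Taylor polynomials of $(1-rz)^{-\nu}$ and note that $w_\nu|(1-rz)^{-\nu}|^2\to1$ boundedly a.e.\ as $r\uparrow1$. Finally, $w_1=|1-z|^2$, so \eqref{min} gives $\rho_n(w_1\mu)\geq\rho_{n+1}(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
The functional equation of $\Gamma_2$ gives
\[
\m(q\,|\,\tau,\lambda_1,\lambda_2)=\Gamma(1-q/\tau)\,\eta_{2,2}\bigl(-q\,|\,(1,\tau),(1+\tau,\tau\lambda_1,\tau\lambda_2)\bigr).
\]
Under the hypotheses all $\Re b_S$ lie between $1+\tau$ and $\sigma$. So for $\Re q<q_*$, \eqref{LK} yields
\begin{equation}\label{mLK}
\m(q\,|\,\tau,\lambda_1,\lambda_2)=\Gamma\Bigl(1-\frac q\tau\Bigr)\exp\int_0^\infty(e^{qt}-1)\frac{(1-e^{-\tau\lambda_1t})(1-e^{-\tau\lambda_2t})}{(e^t-1)(e^{\tau t}-1)}\frac{dt}t.
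\end{equation}
The fraction is non-negative. This proves \eqref{decomp}, with $\beta_{2,2}\leq1$, and infinite divisibility, since the Gumbel law is infinitely divisible.

If $\tau\geq1/2$, the $n$th moment of $\mathcal E^{1/\tau}\beta_{2,2}$ is at most $(2n)!$, and Carleman's criterion applies. If $\tau<1/2$, then $\mathcal E^{1/\tau}$ is Stieltjes indeterminate (this is classical, see \cite[Theorem 3.2]{O16}). Multiplication by an independent $\beta_{2,2}$ keeps distinct laws distinct, because its Mellin transform has no zeros on $i\mathbb R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the integral, cf.\ \cite{BNR},
\begin{equation}\label{disk}
I(l,s_1,s_2)=\int_{\mathbb D}(1-|\gamma|^2)^{l-1}(1-\gamma)^{s_1}(1-\bar\gamma)^{s_2}d^2\gamma=\frac{\pi\,\Gamma(l)\,\Gamma(l+1+s_1+s_2)}{\Gamma(l+1+s_1)\,\Gamma(l+1+s_2)},
\end{equation}
valid for $\Re l>0$ and $\Re(l+1+s_1+s_2)>0$. The binomial series reduces it to Gauss's sum $\frac\pi l\,{}_2F_1(-s_1,-s_2;l+1;1)$.

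\emph{Step 1: the infinite product.} Let $\lambda$ be admissible. Lemma \ref{key} gives (i). By \eqref{disk} and by \eqref{LK} with $(M,N)=(1,2)$, for $\Re q<q_*$,
\[
\E\bigl[(1-|\gamma_j|^2)^{-q}\bigr]=\frac j{j-q/\tau}\exp\int_0^\infty(e^{qt}-1)\frac{e^{-\tau jt}|1-e^{-\tau\lambda t}|^2}{e^t-1}\frac{dt}t.
\]
Let $W_n=n^{-1/\tau}\prod_{j\leq n}(1-|\gamma_j|^2)^{-1}$. Euler's product for the gamma function and \eqref{mLK} show that $\E[W_n^q]\to\m(q\,|\,\tau,\lambda,\bar\lambda)$. A series of independent variables that converges in law converges a.s. Applied to $\log W_n$, this gives $W_n\to W\in(0,\infty)$ a.s., where $W$ has the law \eqref{decomp}. In particular $\gamma_n\to0$ a.s.

By \eqref{szego}, $n^{1/\tau}\rho_n=Z_\lambda/W_n$. Hence $L_\lambda=L(w_\lambda\M_\tau)=Z_\lambda/W$ exists in $(0,\infty)$. Statements (ii) and (iii) for $\lambda$ will follow once we show that $L_\lambda=1$. We also record that $\rho_{n-1}=\rho_n(1-|\gamma_n|^2)^{-1}$ is a product of independent factors by Lemma \ref{key}. Iterating gives $\E[Z_\lambda^q]=\E[(n^{1/\tau}\rho_n)^q]\,\E[W_n^q]$ for imaginary $q$, and so
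\begin{equation}\label{factor}
\E[Z_\lambda^q]=\E[L_\lambda^q]\,\m(q\,|\,\tau,\lambda,\bar\lambda),\qquad q\in i\mathbb R.
\end{equation}

\emph{Step 2: $L_0=1$.} Let $\tau>1$. Replace $A_j,\tilde A_j$, $j\leq l$, by independent copies. The new measure is $e^f\M_\tau$, where $f$ is a real trigonometric polynomial of mean zero, and it has the law of $\M_\tau$. Lemma \ref{comp}, applied in both directions, gives $L(e^f\M_\tau)=L_0$ a.s. So $L_0$ is independent of $(A_j,\tilde A_j)_{j\leq l}$ for every $l$. It is a function of the whole sequence and is therefore constant. Since $\E[Z_0]=\Gamma(1-1/\tau)=\E[W]$, the constant is $1$.

It follows that $\E[Z_0^q]=\Gamma(1-q/\tau)$ for $q\in i\mathbb R$ and $\tau>1$. This identity extends to $\tau=1$ by taking the limit, and to $\tau<1$ by \eqref{stable}. Then \eqref{factor} gives $L_0=1$ for all $\tau>0$.

\emph{Step 3: $L_\lambda=1$.} For admissible $\lambda$, Lemma \ref{comp} gives $L_{\lambda+1}=L_\lambda$, and $L_{\lambda+\nu}\leq L_\lambda$ if $\Re\nu\geq0$. Choose integers $j,l\geq0$ with $0\leq\Re\lambda+j\leq l$. Then
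\[
1=L_l\leq L_{\lambda+j}\leq L_0=1,
\]
so $L_\lambda=1$. This proves (i)--(iii) for all admissible $\lambda$.

\emph{Step 4: the range of $\lambda$.} Let $\sigma>0$, fix $0<p<\min(1,\tau,\sigma)$, and put $\xi=p(1+\tau-p)/\tau$. As $t\to0$,
\[
\frac{e^{pt}-1}{(e^t-1)(e^{\tau t}-1)}=\frac p{\tau t}-\frac\xi2+O(t).
\]
Moreover $\int_0^\infty(1-e^{-st})^2t^{-2}dt=s\log4$, and $\int_0^1(1-e^{-st})^2dt/t=\log s+O(1)$ as $s\to\infty$. Every real $y\geq1$ is admissible, so (iii) and \eqref{mLK} give $\E[Z_y^p]\leq C4^{py}y^{-\xi/2}$. On the arc $|\psi|\leq y^{-1/2}$ we have $w_y\geq4^y(1-\psi^2/4)^y\geq\frac34\,4^y$. By rotation invariance, $\E[\M_\tau(A)^p]\leq C|A|^\xi$ for all arcs $A$. Cut the circle into dyadic arcs around $z=1$ and use the subadditivity of $x^p$:
\[
\E[Z_\lambda^p]\leq C\sum_{j\geq0}2^{-j(2p\Re\lambda+\xi)}=C\sum_{j\geq0}2^{-jp(\sigma-p)/\tau}<\infty.
\]
Thus every $\lambda$ with $\sigma>0$ is admissible.

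If $\sigma\leq0$, take real $y>-\sigma/2\tau$. Since $w_{\lambda+y}\leq4^yw_\lambda$, we have $\E[Z_\lambda^{-1}]\leq4^y\m(-1\,|\,\tau,\lambda+y,\bar\lambda+y)$. As $y\downarrow-\sigma/2\tau$, the factor $1/\Gamma_2(\sigma+2\tau y)$ in \eqref{mdef} tends to $0$ and the others stay bounded. Hence $Z_\lambda=\infty$ a.s.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unequal}]
(i) Write $\lambda_1=y+\nu/2$ and $\lambda_2=y-\nu/2$, with $y$ real and fixed. For $|\Re\nu|\leq1$ we have $\cos(\psi\Re\nu/2)\geq\cos(\psi/2)=|1-z|/2$. Therefore
\[
\tfrac12e^{-\pi|\Im\nu|/2}Z_{y+1/2}\leq\Re Z\leq|Z|\leq e^{\pi|\Im\nu|/2}Z_y.
\]
By Theorem \ref{main}(iii), these bounds dominate $Z^q$ by an integrable variable, locally uniformly in $\nu$. So $\E[Z^q]$ is continuous in the strip $|\Re\nu|\leq1$ and holomorphic inside it. The same is true of \eqref{mdef}, because $\Re(1+\tau+\tau\lambda_j)\geq(1+\sigma)/2>0$. The two functions agree for imaginary $\nu$ by Theorem \ref{main}(iii), and hence on the strip.

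(ii) We have $w_{\lambda_1,\lambda_2}=(1-z)^\nu w_\lambda$, $|Q_n|\leq1$, and $\sum_n|\binom\nu n|<\infty$. This gives \eqref{series}. For $\nu=1$ it reads $Z=Z_\lambda(1-\gamma_1)$. By Theorem \ref{main}, $(1-|\gamma_1|^2)Z_\lambda$ is independent of $\gamma_1$. Consequently
\[
\E[Z^{p_1}\bar Z^{p_2}]=\E[Z_\lambda^q]\,\frac{I(\tau-q,\tau\lambda+p_1,\tau\bar\lambda+p_2)}{I(\tau-q,\tau\lambda,\tau\bar\lambda)},
\]
which is \eqref{joint} by \eqref{disk}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{super} and \ref{crit}]
For $\lambda=0$ the law \eqref{density} is rotation invariant and $|\gamma_n|^2$ is $\mathrm{Beta}(1,\tau n)$. Since $\omega_{n-1}$ depends only on earlier coefficients, \eqref{gamma} shows that $(-\bar u_n)$ has the same law as $(\gamma_n)$. This identifies $\M_\tau/\M_\tau(1)$ with $\Sigma_\tau$.

For $\tau<1$, the Poisson process defining $\M_\tau$ can be realized as follows. The masses are $\M_{1/\tau}(1)^{1/\tau}$ times the jumps of an independent $\tau$-stable subordinator on $[0,1]$, and the positions are i.i.d.\ samples from $\M_{1/\tau}/\M_{1/\tau}(1)$. The normalized ranked jumps are by definition $\mathrm{PD}(\tau,0)$.

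The function in Corollary \ref{crit} is the distribution function of $G_1+\log\M_1(w_\lambda)$. The claim follows from Theorem \ref{main} at $\tau=1$, with $G_2=-\log\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Assume (ii). Then $k(t)=e^{-b_0t}\prod_x(1-e^{-xt})^{m(x)}>0$ and $\kappa>0$. Since $d\leq1$, $k(t)\,dt/t$ is a L\'evy measure, and \eqref{LK} is a L\'evy--Khinchine formula with a real drift. This gives (i) and the last assertion.

Assume (i), and let $\ell=\log\eta_{M,N}$ be given by \eqref{LK}. It is holomorphic for $\Re q>-\Re b_0$. An analytic characteristic function is represented by its integral up to the nearest singularity \cite[Theorem 7.1.1]{Luk}, so $\E[X^q]=e^{\ell(q)}$ in that half-plane. Hence $\ell$ is real and convex on $[0,\infty)$, and
\begin{equation}\label{ridge}
\Re\ell(q)\leq\ell(\Re q),\qquad\Re q\geq0.
\end{equation}
With $r=\max(d,0)$, differentiating \eqref{LK} gives
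\begin{equation}\label{lap}
(-1)^{r+1}\ell^{(r+1)}(q)=\int_0^\infty e^{-qt}t^rk(t)\,dt.
\end{equation}
By uniqueness of Laplace transforms, $k$ is real on $(0,\infty)$. Thus
\[
e^{-(b_0-\bar b_0)t}\prod_x(1-e^{-xt})^{m(x)-m(\bar x)}=1
\]
as meromorphic functions of $t$. Suppose some exponent is non-zero, and take such an $x$ of largest modulus. At $t=2\pi i/x$ the factor indexed by $y$ vanishes only if $y\in\mathbb Zx$. With $|y|\leq|x|$ and $\Re y>0$ this forces $y=x$. The product then has a zero or a pole, a contradiction. So $m(\bar x)=m(x)$ for all $x$, $b_0$ is real, and $\kappa>0$.

It remains to exclude $d\geq2$. The function $t^dk(t)$ is smooth on $[0,\infty)$, equals $\kappa$ at $0$, and decays exponentially with all its derivatives. Two integrations by parts show that \eqref{lap} equals $\kappa/q+O(|q|^{-2})$ as $q\to\infty$, uniformly in $\Re q\geq0$. Integrating $d+1$ times,
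\[
\ell(q)=\frac{(-1)^{d+1}}{d!}\,q^d(\kappa\log q+C)+o(|q|^d),
\]
where $C$ is real because $\ell$ is real on $[0,\infty)$. If $d$ is even, then $\ell(y)/y\to-\infty$ as $y\to+\infty$, contrary to convexity. If $d=3$, then $\Re\ell(iy)\sim\pi\kappa y^3/12$, contrary to \eqref{ridge}. If $d\geq5$ is odd, take $q=ye^{2\pi i/d}$. Then $\Re\ell(q)\sim\kappa y^d\log y/d!$, while $\ell(\Re q)$ is asymptotic to $\cos^d(2\pi/d)$ times this quantity. This again contradicts \eqref{ridge}.
\end{proof}

\section{Conclusion and Open Questions}
\noindent We determined which products $\eta_{M,N}$ with parameters in the right half-plane are Mellin transforms of probability distributions. The members of type $(2,2)$ with conjugate parameters govern the mass of circular chaos against every positive Morris weight, in all three phases. Solving the loop equation gave the law of the whole weighted measure, and with it the atomic spectral measure of the circular beta ensemble.

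Three questions remain. First, when $\nu$ is not an integer, \eqref{series} is an infinite series, and we have no closed form for the joint law of $Z$ and $\bar Z$. Second, we expect \eqref{gumbel} to be the limit law of the centered maximum of the discrete field with potential $\log w_\lambda$ for all $\Re\lambda>-1$, with the singular point omitted. Third, it would be interesting to carry the method over to the Selberg weight on the interval, where canonical moments should replace the coefficients $\gamma_n$.

\end{document}
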